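\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\hA}{\widehat A}
\newcommand{\SSS}{\mathsf{SSS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}\ }

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
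\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{nota}[equation]{Notation}
\newtheorem{facts}[equation]{Facts}
\newtheorem{ex}[equation]{Example}

\title{Superselection sectors for states of zero entropy density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a translation invariant pure state of a quantum spin system on $\bbZ^d$ has zero entropy density if and only if Haag duality holds for almost every randomly roughened half-space.
We deduce that such a state satisfies essential duality for convex cones.
Using this in place of approximate Haag duality, we equip its superselection sectors with a tensor product and a unitary braiding, which is symmetric when $d\geq 3$.
No Hamiltonian, gap or rate of decay is assumed, and periodic and stationary random states are allowed.
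Finally, we show that the resulting category is invariant under quasi-local automorphisms.
\end{abstract}

\maketitle

\section{Introduction}

A pure state of an infinite quantum spin system determines a net of von Neumann algebras.
Place a copy of $M_n(\bbC)$, $n\geq 2$, at each site of $\bbZ^d$, and let $\fA_X\subseteq\fA$ be the UHF algebras of a region $X$ and of the whole lattice.
Given a pure state $\omega$, we let $\fA$ act on its GNS Hilbert space $H$.
Each region then has a smallest and a largest reasonable algebra of observables,
$$
A_X:=\fA_X''
\qquad\qquad\text{and}\qquad\qquad
\hA_X:=(A_{X^c})'.
$$
The region $X$ satisfies \emph{Haag duality} when the two agree.

The point-like excitations over $\omega$ are modelled by \emph{superselection sectors}, the representations of $\fA$ which are equivalent to the GNS representation outside every cone \cite{BF82,Naa11}.
This definition makes sense for any $\omega$, but fusion and braiding require more.
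A sector localized in $X$ maps $\fA_X$ into $\hA_X$, and to compose two sectors one must be able to apply the second to this larger algebra.
The articles \cite{Naa11,FN15,BBC25} therefore use Haag duality for cones or a bounded spread version of it, and \cite{Oga22} assumes \emph{approximate Haag duality}.
By \cite[Thm.~2.5]{LLN26}, the last condition says that $\hA_\Lambda\subseteq A_{\Lambda_\eps}$ for every planar cone $\Lambda$ and every angular widening $\Lambda_\eps$.

It has been an open problem to obtain fusion and braiding from a general property of the state, without such an assumption.
Duality for cones is known for large families of commuting projector models \cite{FN15,OPR25,NPW26}, under the entanglement bootstrap axioms \cite{KO26}, and under an area law which is exact up to $o(1)$ \cite{LvL26}.
Its approximate form persists throughout the corresponding phases \cite{Oga22}, but does not follow from a spectral gap \cite{WW26}.
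For chains there is a complete answer: Liu and van Luijk proved that a translation invariant pure state satisfies half-chain Haag duality exactly when its entropy density vanishes \cite{LvL26}.

In this article we prove that vanishing entropy density is enough for sector theory in every dimension $d\geq 2$.
Our input is a \emph{homogeneous ensemble}, by which we mean a translation invariant Borel probability measure $\mu$ on the pure states of $\fA$.
A translation invariant or periodic pure state gives one, namely the uniform measure on its orbit, and in that case `almost every $\omega$' below simply means the given state.
Disordered and quasi-periodic systems give others.
Writing $B_r:=[-r,r]^d\cap\bbZ^d$ and $S(F)$ for the von Neumann entropy of $\omega$ on a finite region $F$, the \emph{entropy density} is
$$
s(\mu):=\lim_{r\to\infty}\frac{\bbE\,S(B_r)}{|B_r|}.
$$

The theorem of \cite{LvL26} does not extend verbatim to half-spaces, as the cluster state violates Haag duality across a diagonal \cite[Prop.~1.3]{LLN26}.
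We show that it does extend once the boundary is roughened.

\begin{thmalpha}
\label{thm:A}
Let $\mu$ be a homogeneous ensemble on $\bbZ^d$ and let $\theta\in\bbR^d$.
Let $(\xi_x)_{x\in\bbZ^d}$ be i.i.d.\ real random variables, independent of $\omega$, with an everywhere positive density.
Then $s(\mu)=0$ if and only if, for Lebesgue almost every $t\in\bbR$, the region
$$
X_t:=\{x\in\bbZ^d : \theta\cdot x+\xi_x<t\}
$$
almost surely satisfies Haag duality.
\end{thmalpha}

The roughness can be made to grow as slowly as we like, so one of these cuts fits between any two convex cones which point in disjoint sets of directions.
This yields the lattice form of Roberts' \emph{essential duality} \cite{Rob76}.
Using the cones of \S\ref{sec:Geometry} below, we call a pure state \emph{admissible} if it satisfies 2 conditions:
\begin{itemize}
\item (essential duality) $\hA_\Lambda$ and $\hA_\Delta$ commute for any two such cones $\Lambda,\Delta$, and
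\item (infinite) $A_\Lambda$ is an infinite factor for every cone $\Lambda$.
\end{itemize}

\begin{thmalpha}
\label{thm:B}
If $d\geq2$ and $s(\mu)=0$, then $\mu$-almost every $\omega$ is admissible.
\end{thmalpha}

Essential duality asks for less than approximate Haag duality, but the rest of the theory still goes through.

\begin{thmalpha}
\label{thm:C}
The superselection sectors of an admissible state $\omega$ form a $\mathrm C^*$-tensor category $\SSS(\omega)$ with direct sums, subobjects, simple unit, and a unitary braiding.
The braiding is symmetric when $d\geq 3$.
\end{thmalpha}

It is also a property of the whole phase, including those states in it which are not homogeneous.

\begin{thmalpha}
\label{thm:D}
If $\omega$ is admissible and $\alpha$ is a quasi-local automorphism \textup{(}Definition \ref{defn:QuasiLocal}\textup{)}, then $\omega\circ\alpha$ is admissible, and $\SSS(\omega\circ\alpha)\cong\SSS(\omega)$ as braided $\mathrm C^*$-tensor categories.
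\end{thmalpha}

The hypothesis $s(\mu)=0$ follows from any area law, with or without logarithmic corrections, so gapless states are allowed.
For instance, our results apply to every periodic pure state, in any dimension $d\geq2$, which is a thermodynamic limit of projected entangled pair states of bounded bond dimension.
By the area law of the preprint \cite{OAI26}, which our proofs do not use, they also apply to homogeneous ensembles of pure limits of unique, uniformly gapped ground states of bounded finite range Hamiltonians in the plane.
Homogeneity cannot be dropped from Theorem \ref{thm:B} (Example \ref{ex:Cluster}).
We do not prove approximate Haag duality for all cones or the existence of conjugate sectors, and for $d\geq3$ we do not know whether a gap forces $s(\mu)=0$.

The proof of Theorem \ref{thm:A} combines the entropic criterion of \cite{LvL26} with a quantum version of Kieffer's random past formula \cite{Kie75,AMR21} and the finite energy argument of percolation theory \cite{BK89}.
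The identity at its center, \eqref{eq:Area} below, is analogous to the area theorem for erasure decoding \cite{AKB04}, and a classical relative of the method is the entropy approach to global Markov properties in \cite{GKS90}.
The formulas for fusion and braiding are those of \cite{DHR71,BF82}, and we take absorbing representations and mutually disjoint zig-zags from \cite{BBC25}.
Theorem \ref{thm:D} is modelled on the stability results of \cite{CNN20,Oga22}.

\subsection{Cones and zig-zags of caps}
\label{sec:Geometry}

Suppose $d\geq2$, and put $o:=(\frac12,\dots,\frac12)$.
For a subset $K$ of the unit sphere $\bbS\subset\bbR^d$, we write $K':=\bbS\setminus K$ and
$$
\Lambda(K):=\Big\{x\in\bbZ^d : \frac{x-o}{|x-o|}\in K\Big\},
\qquad\text{so that}\qquad
\Lambda(K')=\Lambda(K)^c.
$$
The algebras of $\Lambda(K)$ are denoted $\fA_K$, $A_K$ and $\hA_K$.
A \emph{cap} is a closed round ball in $\bbS$ of radius in $(0,\pi/2)$, and a \emph{cone} is a region $\Lambda(C)$ with $C$ a cap.
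In this notation, essential duality is the statement
\begin{equation}
\label{eq:ED}
\hA_C\subseteq A_{D'}
\qquad\qquad\text{for all disjoint caps }C,D.
\end{equation}

A \emph{zig-zag} is a finite sequence of caps in which any two consecutive terms are nested.
As in \cite[\S4.2]{BBC25}, a \emph{mutually disjoint zig-zag} is its analogue for pairs: a finite sequence of ordered pairs of disjoint caps in which, of any two consecutive pairs, one contains the other componentwise.
We need the following geometric facts.

\begin{enumerate}[label=\textup{(G\arabic*)}]
\item
\label{G:Finite}
\underline{Avoiding finite sets:}
All but countably many $e\in\bbS$ have $\Lambda(\{e\})=\emptyset$.
For such $e$, a given finite set is disjoint from $\Lambda(C)$ for all small caps $C$ centered at $e$.
Hence every cap contains a cap whose cone misses a given finite set.

It follows that a solid circular cone with arbitrary apex contains some $\Lambda(C)$, since it contains one up to a finite set.

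\item
\label{G:Separate}
\underline{Separation:}
For disjoint caps $C,D$, there is a $\theta\in\bbR^d$ such that $\theta\cdot x\to-\infty$ along $\Lambda(C)$ and $\theta\cdot x\to+\infty$ along $\Lambda(D)$.

Indeed, $\bbR_{\geq0}C$ and $\bbR_{\geq0}D$ are convex, contain no line, and meet only at $0$.
So the convex hull of $D\cup(-C)$ is a compact set missing $0$, and we take $\theta$ strictly positive on it.

\item
\label{G:ZigZag}
\underline{Zig-zags:}
Any two caps in a connected open set $U\subseteq\bbS$ are joined by a zig-zag in $U$.

Join the centers by a path in $U$ and shrink both caps to a small radius $\varrho$.
Move the center along the path in steps shorter than $\varrho$, inserting a cap of radius $2\varrho$ at each step.

\item
\label{G:Pairs}
\underline{Mutually disjoint zig-zags:}
Let $U=\bbS\setminus\{e\}\cong\bbR^{d-1}$.
If $d\geq3$, any two pairs of disjoint caps in $U$ are joined by a mutually disjoint zig-zag in $U$.
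If $d=2$, this holds for any two pairs which lie in the same order along $U$.

Argue as in \ref{G:ZigZag}, using a path in the space of ordered pairs of distinct points of $\bbR^{d-1}$.
\end{enumerate}

\section{Nets of algebras and conditional entropy}

In this section, $\omega$ is a fixed pure state with GNS vector $\Omega\in H$.
As $\fA$ is simple, we regard it as an irreducible subalgebra of $B(H)$.
Logarithms are natural.

\begin{facts}
The following hold for every region $X$.
\begin{enumerate}[label=\textup{(N\arabic*)}]
\item
\label{N:Factor}
$A_X$ is a factor, because its center commutes with $\fA$.
\item
\label{N:Finite}
If $F$ is finite and disjoint from $X$, then $A_{X\cup F}\cong A_X\otimes\fA_F$ and $\hA_{X\cup F}\cong\hA_X\otimes\fA_F$, as one sees by splitting the tensor factor $H_F:=(\bbC^n)^{\otimes F}$ off $H$.
In particular, averaging over the unitary group of $\fA_F$ maps $A_{X\cup F}$ onto $A_X$, and Haag duality is unaffected by finite changes of $X$.
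\end{enumerate}
\end{facts}

For a finite set $F$ and a region $X$ disjoint from it, we put
$$
S(F|X):=\inf\big\{S(F\cup G)-S(G) : G\subseteq X\text{ finite}\big\}.
$$

\begin{facts}
Strong subadditivity \cite{LR73} gives the following for finite regions, and they pass to the limit.
All sets appearing in one formula are disjoint.
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item
\label{E:Monotone}
$S(F|X)$ decreases in $X$, equals $\lim_r S(F|X\cap B_r)$, and satisfies $|S(F|X)|\leq|F|\log n$.
\item
\label{E:Chain}
$S(F\cup G|X)=S(F|X)+S(G|X\cup F)$.
\item
\label{E:Weak}
$S(F|X)+S(F|Y)\geq0$.
\end{enumerate}
\end{facts}

\begin{defn}
The \emph{defect} of a region $X$ on a finite set $F$ is
$$
\delta(X;F):=S(F\,|\,X\setminus F)+S(F\,|\,X^c\setminus F).
$$
We write $\delta(X;x)$ when $F=\{x\}$.
\end{defn}

The defect is non-negative by \ref{E:Weak} and depends on $X$ only through $X\setminus F$.
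By \ref{E:Monotone} it is a pointwise limit of continuous functions of $(\omega,X)$, and hence Borel.
Enumerate $F=\{x_1,\dots,x_k\}$ and apply \ref{E:Chain} to the first summand in this order and to the second in the opposite order.
This gives
\begin{equation}
\label{eq:DefectChain}
\delta(X;F)=\sum_{i=1}^k\delta\big((X\setminus F)\cup\{x_1,\dots,x_{i-1}\};\,x_i\big).
\end{equation}

\begin{prop}
\label{prop:Criterion}
The following are equivalent for a region $X$.
\begin{enumerate}
\item $X$ satisfies Haag duality.
\item $\delta(X;B_r)=0$ for all $r$.
\item $\delta(Y;x)=0$ for every site $x$ and every region $Y$ which differs from $X$ by a finite set.
\end{enumerate}
\end{prop}

The equivalence of (1) and (2) is \cite[Thm.~A]{LvL26}, where $\delta(X;B_r)$ appears as a limit of conditional mutual informations.
Theorem \ref{thm:B} only uses (2)$\Rightarrow$(1), so we include a short version of their recovery argument.
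It relies on the theorem of Fawzi and Renner \cite{FR15}: for a state $\rho$ of three finite dimensional systems $P,Q,R$, there is a channel $\mathcal R$ from $Q$ to $QR$ with
\begin{equation}
\label{eq:FR}
\|\rho_{PQR}-(\id_P\otimes\mathcal R)(\rho_{PQ})\|_1\leq2\sqrt{S(P|Q)-S(P|QR)}.
\end{equation}

\begin{proof}
\step{(2)$\Leftrightarrow$(3):}
By \eqref{eq:DefectChain}, (3) implies (2).
Conversely, given $Y$ and $x$, choose $B_r$ containing $x$ and $X\triangle Y$.
Enumerate $B_r$ starting with $(Y\cap B_r)\setminus\{x\}$, followed by $x$.
Then $\delta(Y;x)$ is one of the non-negative summands of $\delta(X;B_r)$.

\step{(2)$\Rightarrow$(1):}
Fix $r\geq1$ and put $F:=B_r$.
By (2), there is an $R>r$ such that $U:=X\cap(B_R\setminus F)$ and $V:=X^c\cap(B_R\setminus F)$ satisfy $S(F|U)+S(F|V)\leq1/r$.
Write $H=H_F\otimes H_U\otimes H_V\otimes\cK$.
The vector $\Omega$ lies in $H_{B_R}\otimes\cK_0$ for a finite dimensional $\cK_0\subseteq\cK$, and purity gives $S(F|U\cK_0)=-S(F|V)$.
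Apply \eqref{eq:FR} to the systems $F,U,\cK_0$.
Compression to $\cK_0$ followed by the adjoint of $\mathcal R$ is a unital completely positive map $\Psi\colon B(H_U\otimes\cK)\to\fA_U$ with
$$
\big|\langle\Omega,(w-(\id_F\otimes\Psi)(w))\Omega\rangle\big|\leq2r^{-1/2}\|w\|
\qquad\qquad
\forall\,w\in\fA_F\otimes B(H_U\otimes\cK).
$$

Now let $z\in\hA_X$.
It commutes with $\fA_V$ and $\fA_{F\setminus X}$, so it lies in $\fA_{F\cap X}\otimes B(H_U\otimes\cK)$.
Thus $z_r:=(\id_F\otimes\Psi)(z)$ belongs to $A_X$, and $\|z_r\|\leq\|z\|$.
Taking $w=a^*zb$ with $a,b\in\fA_{B_r}$ gives
$$
|\langle a\Omega,(z-z_r)b\Omega\rangle|\leq2r^{-1/2}\|a\|\,\|z\|\,\|b\|.
$$
Hence $z_r\to z$ weakly, and $z\in A_X$.
\end{proof}

\section{Haag duality for rough half-spaces}

The idea of this section is to sweep a cut across the lattice in a translation invariant way, moving one site at a time.
The average defect met along the way equals twice the entropy density.
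If the order is random enough, the sweep meets every finite modification of a typical cut, which is what Proposition \ref{prop:Criterion} requires.

\begin{nota}
For this section, $\omega$ has law $\mu$, and $\theta$, $\xi_x$ and $X_t$ are as in Theorem \ref{thm:A}.
The density of $\xi_x$ is denoted by $p$.
Almost surely, the numbers $\theta\cdot x+\xi_x$ are distinct and so order $\bbZ^d$ totally.
The \emph{past} of $x$ is
$$
P_x:=\{y : \theta\cdot y+\xi_y<\theta\cdot x+\xi_x\}.
$$
Since $\theta\cdot y-\theta\cdot x$ depends only on $y-x$, translating both $\omega$ and $P_x$ by $-x$ gives a pair with the same law as $(\omega,P_0)$.
\end{nota}

\subsection{The average defect}

\begin{lem}
\label{lem:RandomPast}
The limit $s(\mu)$ exists, and $\bbE\,S(0|P_0)=s(\mu)=\bbE\,S(0\,|\,P_0^c\setminus\{0\})$.
\end{lem}
\begin{proof}
By \ref{E:Chain}, $S(B_r)=\sum_{x\in B_r}S(x|P_x\cap B_r)$.
By \ref{E:Monotone}, each summand lies between $S(x|P_x)$ and $\log n$, and for $x\in B_{r-k}$ it is at most $S(x|P_x\cap(x+B_k))$.
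Taking expectations, we obtain for every $k$ that
$$
\bbE\,S(0|P_0)
\leq\liminf_r\frac{\bbE\,S(B_r)}{|B_r|}
\leq\limsup_r\frac{\bbE\,S(B_r)}{|B_r|}
\leq\bbE\,S(0|P_0\cap B_k).
$$
As $k\to\infty$, the right side tends to the left side by bounded convergence.
The same argument applies to the reversed order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $g(t):=\bbE\,\delta(X_t;0)\geq0$.
Lemma \ref{lem:RandomPast} says that $\bbE\,\delta(P_0;0)=2s(\mu)$.
We have $P_0=X_{\xi_0}$, and $\delta(X_t;0)$ is a function of $\omega$ and $(\xi_y)_{y\neq0}$, which are independent of $\xi_0$.
Therefore
\begin{equation}
\label{eq:Area}
\int_\bbR g(t)\,p(t)\,dt=2s(\mu).
\end{equation}
If $s(\mu)>0$, then $g>0$ on a set of positive measure.
For $t$ in this set, Haag duality for $X_t$ fails with positive probability by Proposition \ref{prop:Criterion}.

Suppose now that $s(\mu)=0$.
As $p>0$ everywhere, $g=0$ almost everywhere.
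By translation invariance, $\bbE\,\delta(X_t;x)=g(t-\theta\cdot x)$.
There are countably many sites, so for almost every $t$,
\begin{equation}
\label{eq:AllSites}
\text{almost surely,}\qquad\delta(X_t;x)=0\quad\forall\,x\in\bbZ^d.
\end{equation}
Fix such a $t$.
The events $\{x\in X_t\}$ are independent of each other and of $\omega$, and each has probability strictly between $0$ and $1$.
Hence for every finite set $F$, the laws of $(\omega,X_t\triangle F)$ and $(\omega,X_t)$ have the same null sets, and \eqref{eq:AllSites} also holds for $X_t\triangle F$.
There are countably many $F$, so $X_t$ almost surely satisfies condition (3) of Proposition \ref{prop:Criterion}.
\end{proof}

\subsection{Essential duality}

From now on we assume $s(\mu)=0$.
The freedom to choose $p$ turns Theorem \ref{thm:A} into a statement about deterministic regions.

\begin{thm}
\label{thm:Separation}
Let $X,Y$ be disjoint regions, and suppose there is a $\theta\in\bbR^d$ such that the sets
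$$
\{x\in X:\theta\cdot x\geq-k\}
\qquad\qquad\text{and}\qquad\qquad
\{y\in Y:\theta\cdot y\leq k\}
$$
are finite for every $k$.
Then for $\mu$-almost every $\omega$, some region $Z$ with $X\subseteq Z\subseteq Y^c$ satisfies Haag duality.
In particular, $\hA_X\subseteq A_{Y^c}$.
\end{thm}
\begin{proof}
Let $N_k<\infty$ be the number of $x\in X\cup Y$ with $k\leq|\theta\cdot x|/2<k+1$.
Choose an everywhere positive density $p$ such that $\bbP(|\xi_0|\geq k)\leq2^{-k}/(1+N_k)$ for all $k\geq1$.
Then
$$
\sum_{x\in X\cup Y}\bbP\big(|\xi_x|\geq|\theta\cdot x|/2\big)\leq N_0+1.
$$
By the Borel--Cantelli lemma, almost surely $\theta\cdot x+\xi_x$ tends to $-\infty$ along $X$ and to $+\infty$ along $Y$.
Thus for each $t$, the region $Z:=(X_t\cup X)\setminus Y$ differs from $X_t$ by a finite set.
For a suitable $t$, it almost surely satisfies Haag duality by Theorem \ref{thm:A} and \ref{N:Finite}, and we conclude by Fubini's theorem.
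Finally, $\hA_X\subseteq\hA_Z=A_Z\subseteq A_{Y^c}$.
\end{proof}

The next lemma adapts a standard argument for translation invariant states \cite[Thm.~5.1]{Naa11}.

\begin{lem}
\label{lem:Infinite}
For each cap $C$, the factor $A_C$ is almost surely infinite.
\end{lem}
\begin{proof}
Choose sites $x_k$ with $x_k+B_k\subseteq\Lambda(C)\setminus B_k$.
For a local operator $a$, let $a_k$ be its translate by $x_k$.
Every weak cluster point of $(a_k)$ commutes with $\fA$ and so is a scalar.
Hence $a_k-\omega(a_k)1\to0$ weakly.

Suppose $A_C$ is finite.
Its normal trace agrees on $\fA_C$ with the unique trace $\tr$ of $\fA$, and $a_k\in\fA_C$ for large $k$.
Thus $\omega(a_k)\to\tr(a)$ for all local $a$, so $\omega$ lies in the Borel set
$$
N:=\{\omega : S(x_k+B_r)\to|B_r|\log n\text{ for every }r\}.
$$
By Fatou's lemma and translation invariance, $\mu(N)|B_r|\log n\leq\bbE\,S(B_r)$ for all $r$.
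Hence $\mu(N)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Consider the countably many caps with rational radius and center in a fixed countable dense set.
By \ref{G:Separate}, Theorem \ref{thm:Separation} and Lemma \ref{lem:Infinite}, almost every $\omega$ satisfies both admissibility conditions for these caps.
Any two disjoint caps lie in two disjoint members of this family, and every cap contains a member.
So both conditions hold for all caps.
\end{proof}

\begin{ex}
\label{ex:Cluster}
Small entropy does not suffice without homogeneity.
Consider the cluster chain, the pure state of qubits indexed by $\bbZ$ with stabilizers $\mathsf Z_{j-1}\mathsf X_j\mathsf Z_{j+1}$.
A non-trivial finite product of these has two adjacent sites at each end of its support.
So none is supported on the odd sites, and for odd $j$, the only one supported on $j$ and the even sites is $\mathsf Z_{j-1}\mathsf X_j\mathsf Z_{j+1}$.
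Hence $\delta(\text{even};j)=0+\log2$, and Haag duality fails for the even sites.
This is the mechanism behind the examples of \cite{LLN26}.

Now place the even sites far out on the positive part of a coordinate axis of $\bbZ^d$, $d\geq2$, the odd sites far out on the negative part, and a pure product state elsewhere.
A cube of side $L$ has entropy at most $L\log2$.
However, an operator of the chain which commutes with the odd sites and is not generated by the even sites violates \eqref{eq:ED} for two caps centered on the axis.
\end{ex}

\section{Fusion of superselection sectors}
\label{sec:Fusion}

For the rest of the article, $d\geq2$ and $\omega$ is an admissible state.
Our first task is to extend every sector to the dual algebras $\hA_C$.

\subsection{Superselection sectors}

\begin{defn}
A \emph{superselection sector} is a representation $\pi$ of $\fA$ whose restriction to $\fA_{C'}$ is unitarily equivalent to the defining representation on $H$ for every cap $C$.
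We write $\pi_{C'}$ for the normal extension of this restriction to $A_{C'}$.
A \emph{morphism} $T\colon\pi\to\sigma$ is a bounded operator with $T\pi(a)=\sigma(a)T$ for all $a\in\fA$.
A sector on $H$ is \emph{localized} in $C$ if it is the identity on $\fA_{C'}$.
\end{defn}

By \ref{G:Finite}, allowing cones with arbitrary apex would give the same sectors.
Each sector is unitarily equivalent to one localized in any prescribed cap.

We use the following from \cite[\S2.1]{BBC25}.
A normal representation of a von Neumann algebra on a separable Hilbert space is \emph{absorbing} exactly when it is faithful with properly infinite commutant, and any two absorbing representations are unitarily equivalent.

\begin{lem}
\label{lem:Normal}
A unital representation $\pi$ of $\fA$ on a non-zero separable Hilbert space is a sector if and only if $\pi|_{\fA_{C'}}$ extends normally to $A_{C'}$ for every cap $C$.
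In particular, direct sums and non-zero subrepresentations of sectors are sectors.
\end{lem}
\begin{proof}
Suppose the normal extensions $\pi_{C'}$ exist.
They are faithful by \ref{N:Factor}.
Given $C$, choose a cap $D$ disjoint from it.
Then $\pi(\fA_C)''=\pi_{D'}(A_C)$ is an infinite factor commuting with $\pi_{C'}(A_{C'})$, so $\pi_{C'}$ is absorbing.
The same is true of the defining representation, so the two are equivalent.
The converse is clear.
\end{proof}

\begin{lem}
\label{lem:Extension}
Let $\pi$ be a sector and $C$ a cap.
The restriction of $\pi_{D'}$ to $\hA_C$, which is defined by \eqref{eq:ED}, is the same for all caps $D$ disjoint from $C$.
\end{lem}
\begin{proof}
If $D_1\subseteq D_2$, then $\pi_{D_1'}$ extends $\pi_{D_2'}$.
Now apply \ref{G:ZigZag} to the connected open set $C'$.
\end{proof}

\subsection{Definition of fusion}

\begin{construction}
Fix $e\in\bbS$ with $\Lambda(\{e\})=\emptyset$, and call a cap \emph{allowed} if it does not contain $e$.
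The letter $G$ now denotes a cap centered at $e$.
The algebras $A_{G'}$ increase as $G$ shrinks, and we put
$$
\fB:=\overline{\bigcup\nolimits_G A_{G'}}^{\,\|\cdot\|}.
$$
This algebra contains $\fA$ by \ref{G:Finite}, and it contains $\hA_C$ for every allowed $C$ by \eqref{eq:ED}.
For a sector $\pi$ on $H$, the maps $\pi_{G'}$ combine to the unique $*$-homomorphism $\fB\to B(H)$ which extends $\pi$ and is normal on each $A_{G'}$.
We denote it by $\pi$ again.
Morphisms intertwine these extensions.
\end{construction}

\begin{facts}
Let $C,D$ be allowed caps, and let $\pi,\sigma$ be sectors localized in $C,D$ respectively.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item
\label{S:Trivial}
If $E$ is an allowed cap disjoint from $C$, then $\pi$ is the identity on $\hA_E$.
\begin{proof}
By Lemma \ref{lem:Extension}, $\pi_{G'}$ agrees on $\hA_E$ with $\pi_{C'}=\id$ when $G$ is small.
\end{proof}

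\item
\label{S:Endo}
We have $\pi(\fA_C)\subseteq\hA_C$, and $\pi(A_{G'})\subseteq A_{G'}$ for all small $G$.
So $\pi$ is an endomorphism of $\fB$.
\begin{proof}
The algebra $\pi(\fA_C)$ commutes with $\pi(\fA_{C'})=\fA_{C'}$, so it lies in $\hA_C$.
If $G$ is disjoint from $C$, then $\hA_C\subseteq A_{G'}$, and $\pi$ fixes the remaining generators of $\fA_{G'}$.
Now use normality.
\end{proof}

\item
\label{S:Morphism}
Every morphism $T\colon\pi\to\sigma$ lies in $\fB$.
If $C=D$, then $T\in\hA_C$.
\begin{proof}
If $C=D$, then $T$ commutes with $\fA_{C'}$.
In general, choose by \ref{G:ZigZag} a zig-zag of allowed caps $C=C_0,\dots,C_k=D$ and sectors $\pi_i\cong\pi$ localized in $C_i$, with $\pi_0=\pi$.
Then $T$ is a product of unitaries $\pi_i\to\pi_{i+1}$ and a morphism $\pi_k\to\sigma$.
Each factor connects two sectors localized in a common allowed cap, and so lies in $\fB$.
\end{proof}
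\end{enumerate}
\end{facts}

\begin{defn}
The objects of $\SSS(\omega)$ are the sectors $\Ad(u)\circ\pi$, where $u\in\fB$ is unitary and $\pi$ is localized in an allowed cap.
Its morphisms are all morphisms of sectors.
\end{defn}

Every sector is equivalent to an object, so $\SSS(\omega)$ is equivalent to the category of all sectors.
It has direct sums and subobjects by Lemma \ref{lem:Normal}.
By \ref{S:Endo} and \ref{S:Morphism}, its objects are endomorphisms of $\fB$ and its morphisms lie in $\fB$.

\begin{prop}
\label{prop:Fusion}
The formulas
$$
\pi\otimes\sigma:=\pi\circ\sigma
\qquad\qquad\text{and}\qquad\qquad
T\otimes W:=T\pi(W)=\check\pi(W)T
$$
for $T\colon\pi\to\check\pi$ and $W\colon\sigma\to\check\sigma$ make $\SSS(\omega)$ a strict $\mathrm C^*$-tensor category with simple unit.
\end{prop}
\begin{proof}
The endomorphisms of $\fB$ with intertwiners in $\fB$ form a strict $\mathrm C^*$-tensor category under these formulas.
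The identity is an object, and it is simple because $\omega$ is pure.
It remains to see that $\pi\circ\sigma$ is an object.

Let $C$ be any allowed cap.
By \ref{S:Morphism}, we can write $\pi=\Ad(u)\circ\pi^C$ and $\sigma=\Ad(v)\circ\sigma^C$ with $\pi^C,\sigma^C$ localized in $C$ and $u,v\in\fB$.
Then
$$
\pi\circ\sigma=\Ad\big(u\pi^C(v)\big)\circ\pi^C\circ\sigma^C.
$$
So $\pi\circ\sigma$ is unitarily implemented on $\fA_{C'}$.
As every cap contains an allowed cap, $\pi\circ\sigma$ restricts to a sector on $\fA$.
By \ref{S:Endo} it is normal on each $A_{G'}$, so it is the canonical extension of this sector.
Finally, $\pi^C\circ\sigma^C$ is localized in $C$ and $u\pi^C(v)\in\fB$.
\end{proof}

\section{Braiding of superselection sectors}
\label{sec:Braiding}

\begin{lem}
\label{lem:Commute}
Let $C,D$ be disjoint allowed caps.
Suppose $\pi,\check\pi$ are localized in $C$ and $\sigma,\check\sigma$ are localized in $D$.
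Then $\pi\otimes\sigma=\sigma\otimes\pi$, and $T\otimes W=W\otimes T$ for all $T\colon\pi\to\check\pi$ and $W\colon\sigma\to\check\sigma$.
\end{lem}
\begin{proof}
By \ref{S:Trivial} and \ref{S:Endo}, both $\pi\circ\sigma$ and $\sigma\circ\pi$ equal $\pi$ on $\fA_C$, equal $\sigma$ on $\fA_D$, and fix $\fA_{C'\cap D'}$.
These algebras generate $\fA$.
Next, $T\in\hA_C$ and $W\in\hA_D$ by \ref{S:Morphism}, so $T\otimes W=TW$ and $W\otimes T=WT$ by \ref{S:Trivial}.
These agree by essential duality.
\end{proof}

\begin{construction}
Call an ordered pair $(C,D)$ of disjoint allowed caps \emph{positive} if either $d\geq3$, or $d=2$ and $C$ precedes $D$ counterclockwise from $e$.
Given objects $\pi,\sigma$, choose a positive pair and unitaries $u\colon\pi\to\pi^C$ and $v\colon\sigma\to\sigma^D$ to sectors localized in $C$ and $D$.
By Lemma \ref{lem:Commute}, we may define the unitary
\begin{equation}
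\label{eq:Braiding}
\beta_{\pi,\sigma}:=(v\otimes u)^*(u\otimes v)\colon\pi\otimes\sigma\to\sigma\otimes\pi.
\end{equation}
\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:C}]
In view of \S\ref{sec:Fusion}, it remains to check that $\beta$ is a braiding, and that it is symmetric for $d\geq3$.

\step{Naturality:}
Fix $(C,D)$.
Let $T\colon\pi\to\check\pi$ and $W\colon\sigma\to\check\sigma$, and let $\check u,\check v$ be the choices made for $\check\pi,\check\sigma$.
Lemma \ref{lem:Commute} applies to $\check uTu^*$ and $\check vWv^*$, so
\begin{align*}
\beta_{\check\pi,\check\sigma}(T\otimes W)
&=(\check v\otimes\check u)^*(\check uTu^*\otimes\check vWv^*)(u\otimes v)\\
&=(\check v\otimes\check u)^*(\check vWv^*\otimes\check uTu^*)(u\otimes v)
=(W\otimes T)\beta_{\pi,\sigma}.
\end{align*}

\step{Independence of choices:}
Taking $T$ and $W$ to be identities shows that for fixed $(C,D)$, the unitary $\beta_{\pi,\sigma}$ does not depend on $u,v$.
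A choice of $u,v$ for one pair is also a choice for any larger pair.
So $\beta_{\pi,\sigma}$ is constant along mutually disjoint zig-zags of allowed caps, and by \ref{G:Pairs} it does not depend on the positive pair.

\step{Monoidality:}
By naturality, it suffices to prove
$$
\beta_{\pi\otimes\sigma,\tau}=(\beta_{\pi,\tau}\otimes1_\sigma)(1_\pi\otimes\beta_{\sigma,\tau})
$$
when $\pi,\sigma$ are localized in $C$ and $\tau$ is localized in $D$.
Then $\pi\otimes\sigma$ is localized in $C$, and all three braidings equal $1$.
The relation for $\beta_{\pi,\sigma\otimes\tau}$ follows in the same way, with $\sigma$ localized in $D$.

\step{Symmetry:}
If $d\geq3$, then $(D,C)$ is also positive, and using it gives $\beta_{\sigma,\pi}=(u\otimes v)^*(v\otimes u)=\beta_{\pi,\sigma}^*$.
\end{proof}

\begin{prop}
Up to braided equivalence, $\SSS(\omega)$ does not depend on $e$.
\end{prop}
\begin{proof}
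Given two choices of $e$, take a cap $C$ which is allowed for both.
The sectors localized in $C$ form a full tensor subcategory of either category, and both inclusions are equivalences.
By \ref{S:Endo} and \ref{S:Morphism}, their fusion only involves the extensions of sectors to $\hA_C$.
So does their braiding, if we compute it with a positive pair inside $C$.
These extensions do not depend on $e$ by Lemma \ref{lem:Extension}.
\end{proof}

The Doplicher--Roberts theorem \cite{DR89} identifies a symmetric $\mathrm C^*$-tensor category with conjugates, direct sums, subobjects and simple unit with the finite dimensional unitary representations of a compact group, where the symmetry is twisted by a central element of square $1$.
Combined with Theorems \ref{thm:B} and \ref{thm:C}, it gives the following.

\begin{cor}
Let $\omega$ be a periodic pure state of zero entropy density on $\bbZ^d$ with $d\geq3$.
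The sectors of $\omega$ which have conjugates form the representation category of a compact group, with the Bose--Fermi grading given by a central element of square $1$.
\end{cor}

\section{Equivalence of categories under quasi-local automorphisms}

\begin{defn}
\label{defn:QuasiLocal}
An automorphism $\alpha$ of $\fA$ is \emph{quasi-local} if there are $c>0$ and $\kappa>2d$ such that for all disjoint regions $X,Y$ and all $a\in\fA_X$ and $b\in\fA_Y$,
$$
\|[\alpha(a),b]\|\leq\eps(X,Y)\|a\|\,\|b\|,
\qquad\text{where}\qquad
\eps(X,Y):=c\sum_{x\in X,\,y\in Y}|x-y|^{-\kappa}.
$$
\end{defn}

This Lieb--Robinson bound holds for quantum cellular automata, for finite time evolutions under rapidly decaying interactions, and for the spectral flow along a smooth gapped path of finite range interactions \cite{BMNS12}.

\begin{nota}
We put $\fA^\alpha_X:=\alpha(\fA_X)\subseteq B(H)$, and we mark everything constructed from this second net with a superscript $\alpha$.
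The GNS representation of $\omega\circ\alpha$ is $\alpha\colon\fA\to B(H)$.
Hence $\omega\circ\alpha$ is admissible exactly when the second net is, and $\pi\mapsto\pi\circ\alpha$ then identifies $\SSS^\alpha$ with $\SSS(\omega\circ\alpha)$.
The inequality in Definition \ref{defn:QuasiLocal} is symmetric in the two nets, so the facts below also hold with their roles exchanged.
\end{nota}

\begin{facts}
Let $X,Y$ be disjoint regions.
\begin{enumerate}[label=\textup{(Q\arabic*)}]
\item
\label{Q:Small}
If $K,L\subseteq\bbS$ have disjoint closures and $F$ is finite, then $\eps(\Lambda(K)\cup F,\Lambda(L)\setminus B_r)\to0$ as $r\to\infty$.
\begin{proof}
For $x\in\Lambda(K)$ and $y\in\Lambda(L)$, the distance $|x-y|$ is at least a fixed multiple of $|x-o|+|y-o|$.
As $\kappa>2d$, we are looking at the tail of a convergent sum.
The same is true of the terms with $x\in F$.
\end{proof}

\item
\label{Q:Near}
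Every $a$ in the unit ball of $\fA^\alpha_X$ is within $\eps(X,Y)$ of some $a^\flat$ in the unit ball of $\fA_{Y^c}$.
The same holds for $A^\alpha_X$ and $A_{Y^c}$.
\begin{proof}
Averaging over the unitary group of $\fA_{Y\cap B_r}$ moves $a$ by at most $\eps(X,Y)$, and these averages converge in norm to an element of $\fA_{Y^c}$.
For the weak closures, use Kaplansky's density theorem and weak compactness of the unit ball.
\end{proof}

\item
\label{Q:Intertwiner}
Let $\rho,\pi$ be representations of $\fA$ on $H$, with $\rho$ the identity on $\fA^\alpha_{X^c}$ and $\pi$ the identity on $\fA_Y$.
Then any unitary $u\colon\rho\to\pi$ is within $2\eps(X,Y)$ of the unit ball of $\hA_{Y^c}$.
\begin{proof}
By \ref{Q:Near}, a unitary $b\in\fA_Y$ is within $\eps(X,Y)$ of $\fA^\alpha_{X^c}$.
Hence $\|bu-ub\|=\|\rho(b)-b\|\leq2\eps(X,Y)$.
Average $u$ over the unitary groups of $\fA_{Y\cap B_r}$ and take a weak cluster point.
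\end{proof}
\end{enumerate}
\end{facts}

The estimates above are only approximate, but the conclusions we draw from them are exact.
The removal of finite regions in Step 2 below follows \cite[Lem.~2.2]{LLN26}.

\begin{proof}[Proof of Theorem \ref{thm:D}]
We show that the second net is admissible and that $\SSS^\alpha=\SSS(\omega)$ as braided tensor categories.

\step{Step 1:} \emph{Each $A^\alpha_C$ is infinite.}
By \ref{G:Finite} and \ref{Q:Small}, there is a cap $C_1\subset C$ with $\eps(\Lambda(C_1),\Lambda(C'))<1/2$.
Take a non-unitary isometry $v\in A_{C_1}$, and by \ref{Q:Near} an element $w\in A^\alpha_C$ with $\|v-w\|<1/2$.
Then $w$ is bounded below by $1/2$.
If it were invertible, then $v=w(1+w^{-1}(v-w))$ would be invertible too.
So $w(w^*w)^{-1/2}$ is a non-unitary isometry in $A^\alpha_C$.

\step{Step 2:} \emph{The second net satisfies essential duality.}
Let $C,D$ be disjoint caps, and choose disjoint caps $C_1,D_1$ containing them in their interiors.
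Let $u\in\hA^\alpha_C$ be unitary and let $\eta>0$.
Apply \ref{Q:Intertwiner} with $\rho=\Ad(u^*)$, $\pi=\id$, $X=\Lambda(C)$ and $Y=\Lambda(C_1')\setminus B_r$.
For large $r$, it shows that $u$ is within $\eta$ of the unit ball of
$$
\hA_{\Lambda(C_1)\cup B_r}\subseteq A_{\Lambda(D_1')\cup B_r},
$$
where the inclusion follows from \eqref{eq:ED} and \ref{N:Finite}.
By \ref{Q:Small} and \ref{Q:Near}, $u$ is then within $2\eta$ of $A^\alpha_{\Lambda(D')\cup B_R}$ for large $R$.
Averaging over the unitary group of $\fA^\alpha_{\Lambda(D)\cap B_R}$ fixes $u$ and maps this algebra onto $A^\alpha_{D'}$.
So $u$ is within $2\eta$ of $A^\alpha_{D'}$.
As $\eta$ was arbitrary, $u\in A^\alpha_{D'}$.

\step{Step 3:} \emph{The two nets have the same sectors, $\fB^\alpha=\fB$, and the two extensions of a sector agree.}
Let $\pi$ be a sector of the first net, $C$ a cap, and $\eta>0$.
By \ref{G:Finite} and \ref{Q:Small}, there is a cap $C_1\subset C$ with $\eps(\Lambda(C'),\Lambda(C_1))\leq\eta$.
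If $C$ is centered at $e$, we take $C_1$ centered at $e$.

Let $(a_i)$ be a net in the unit ball of $\fA^\alpha_{C'}$ converging weakly to $a$, and let $z$ be a weak cluster point of $(\pi(a_i))$.
Choose $a_i^\flat\in\fA_{C_1'}$ as in \ref{Q:Near}, and pass to a subnet along which $\pi(a_i)\to z$ and $a_i^\flat\to b\in A_{C_1'}$ weakly.
Then
\begin{equation}
\label{eq:Compare}
\|a-b\|\leq\eta
\qquad\qquad\text{and}\qquad\qquad
\|z-\pi_{C_1'}(b)\|\leq\eta.
\end{equation}
If $a=0$, this gives $\|z\|\leq2\eta$ for all $\eta$, so $z=0$.
Thus $\pi$ is weakly continuous at $0$ on the unit ball of $\fA^\alpha_{C'}$, and by Kaplansky's density theorem it extends normally to $A^\alpha_{C'}$.
By Lemma \ref{lem:Normal} and Steps 1 and 2, $\pi$ is a sector of the second net.

For general $a$, we now know that $z=\pi^\alpha_{C'}(a)$.
When $C$ is centered at $e$, we have $b\in\fB$, so \eqref{eq:Compare} shows that $a\in\fB$ and $\pi^\alpha(a)=\pi(a)$.
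Exchanging the two nets completes the step.

\step{Step 4:} \emph{The two categories have the same objects.}
Let $\rho$ be localized in an allowed cap $C$ for the second net, and let $C_1$ be an allowed cap containing $C$ in its interior.
Choose a unitary $u\colon\rho\to\pi$ with $\pi$ localized in $C_1$ for the first net.
By \ref{Q:Small} and \ref{Q:Intertwiner},
\begin{equation}
\label{eq:AlmostLocalized}
\text{the distance from $u$ to the unit ball of $\hA_{\Lambda(C_1)\cup B_r}$ tends to $0$ as $r\to\infty$.}
\end{equation}
These algebras lie in $\fB$ by \ref{N:Finite}, so $u\in\fB$, and $\rho$ is an object of $\SSS(\omega)$.
By symmetry and Step 3, $\SSS^\alpha=\SSS(\omega)$ as tensor categories.

\step{Step 5:} \emph{The two braidings agree.}
Let $\rho,\tau$ be objects.
By naturality, $\|\beta_{\rho,\tau}-\beta^\alpha_{\rho,\tau}\|$ depends only on the unitary equivalence classes of $\rho$ and $\tau$.
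So we may take $\rho,\pi,u,C,C_1$ as in Step 4, with $(C_1,D_0)$ positive for some cap $D_0$.

Let $\eta>0$.
By \eqref{eq:AlmostLocalized}, there are $r$ and a contraction $u_1\in\hA_{\Lambda(C_1)\cup B_r}$ with $\|u-u_1\|\leq\eta$.
By \ref{G:Finite} and \ref{Q:Small}, there are caps $D\subset D_1\subseteq D_0$ with
$$
\Lambda(D_1)\cap B_r=\emptyset
\qquad\qquad\text{and}\qquad\qquad
2\eps(\Lambda(D),\Lambda(D_1'))\leq\eta.
$$
We may take $\tau$ localized in $D$ for the second net, so that $\beta^\alpha_{\rho,\tau}=1$.
Choose a unitary $v\colon\tau\to\sigma$ with $\sigma$ localized in $D_1$ for the first net.
By \ref{Q:Intertwiner}, there is a contraction $v_1\in\hA_{D_1}$ with $\|v-v_1\|\leq\eta$.

The operator $u_1$ is a finite sum of products of elements of $\hA_{C_1}$ and $\fA_{B_r}\subseteq\fA_{D_1'}$.
So \ref{S:Trivial} gives $\sigma(u_1)=u_1$ and $\pi(v_1)=v_1$, and essential duality gives $u_1v_1=v_1u_1$.
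By \eqref{eq:Braiding},
$$
\|\beta_{\rho,\tau}-1\|
=\|u\otimes v-v\otimes u\|
=\|\pi(v)u-\sigma(u)v\|
\leq\|v_1u_1-u_1v_1\|+4\eta
=4\eta.
$$
As $\eta$ was arbitrary, $\beta=\beta^\alpha$.
\end{proof}

\end{document}
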